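\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate,mathrsfs,hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\C}{\operatorname{C}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\Z}{\operatorname{Z}}
\newcommand{\rO}{\operatorname{O}}
\newcommand{\rH}{\operatorname{H}}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bT}{\mathbf T}
\newcommand{\cE}{\mathscr E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\hS}{\widehat S}
\newcommand{\tG}{\widetilde G}
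\newcommand{\ty}[1]{\mathsf{#1}}
\let\vhi=\varphi
\let\eps=\varepsilon

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cond}[thm]{Condition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[An equivariant Fong--Swan theorem]{An equivariant Fong--Swan theorem for arbitrary finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G\trianglelefteq A$ be finite groups and let $p$ be any prime. We prove that the irreducible $p$-Brauer characters of $G$ embed $A$-equivariantly into its irreducible ordinary characters, with the cohomology classes of Clifford theory preserved. Consequently, conditions on stabilizers and extendibility, such as the $A(\infty)$ condition, pass from ordinary to Brauer characters in every finite group.
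\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and let $G\trianglelefteq A$ be finite groups. To an irreducible ordinary or $p$-Brauer character $\theta$ of $G$, Clifford theory attaches the stabilizer $A_\theta$ and a cohomology class $c_A(\theta)$ of $A_\theta/G$. These invariants govern the characters above $\theta$. In particular, $\theta$ extends to a group $X$ with $G\le X\le A_\theta$ exactly when $c_A(\theta)$ restricts trivially to $X/G$.

Fix an algebraically closed field $k$ of characteristic $p$, together with the identification of $p'$-roots of unity that defines Brauer characters. For every finite group $X$, this identifies $\rH^2(X,k^\times)$ with the $p'$-part of $\rH^2(X,\CC^\times)$. We can therefore ask whether the modular Clifford theory of $G$ is contained in the ordinary one.

\begin{cond}[Lifting condition]\label{cond:lift}
There is an $A$-equivariant injection $\iota\colon\IBr(G)\to\Irr(G)$ such that $c_A(\iota(\vhi))=c_A(\vhi)$ for every $\vhi\in\IBr(G)$.
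\end{cond}

The model is the Fong--Swan theorem: irreducible Brauer characters of a $p$-solvable group lift to characteristic zero. Isaacs \cite{Is78} showed that the lifts can be chosen compatibly with automorphisms. For other groups lifts need not exist, and the usual substitute is a unitriangular basic set that is stable under automorphisms. Such sets were constructed for special linear and unitary groups by Denoncin \cite{De17}, building on Kleshchev--Tiep \cite{KT09}. They were applied to the inductive conditions for Alperin's weight conjecture and for coprime actions in \cite{FLZ21,FS23}.

Recently Feng and Wu \cite{FW26} obtained several comparisons without unitriangularity. They proved that maximal extendibility passes from ordinary to Brauer characters. They deduced the Brauer $A(\infty)$ condition for groups of Lie type from the ordinary one. At good non-defining primes they also found an equivariant bijection between Brauer characters and a basic set, and they used this to prove Navarro's conjecture on coprime actions for $p>3$. We show that such comparisons are instances of a property of all finite groups.

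\begin{thm}\label{thm:main}
Condition~\ref{cond:lift} holds for all finite groups $G\trianglelefteq A$ and all primes $p$. Given a $p'$-subgroup $Z\le G\cap\Z(A)$, one can arrange that $\vhi$ and $\iota(\vhi)$ always lie over the same character of $Z$.
\end{thm}

The following consequence was proved in \cite[Thm.~4.1]{FW26} under the additional assumptions that $C\trianglelefteq A=CD$, $C\cap D=G$, $C/G$ is abelian, and $C/G\Z(C)$ is cyclic or elementary abelian of rank two.

\begin{cor}\label{cor:transfer}
Let $G\trianglelefteq A$, and let $C$ and $D$ be any subgroups of $A$ containing $G$. Suppose that each $\chi\in\Irr(G)$ has a $C$-conjugate $\chi_0$ which extends to $D_{\chi_0}$ and satisfies $A_{\chi_0}=C_{\chi_0}D_{\chi_0}$. Then the same is true of each $\vhi\in\IBr(G)$.
\end{cor}

We also obtain an equivariant form of the inequality $|\IBr(G)|\le|\Irr(G)|$. For a cyclic group of operators it follows from Brauer's permutation lemma, which has no analogue for general operator groups.

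\begin{cor}\label{cor:orbits}
If a finite group $B$ acts by automorphisms on a finite group $G$, then $\IBr(G)$ is isomorphic to a $B$-subset of $\Irr(G)$. In particular, $B$ fixes at most as many irreducible Brauer characters as irreducible ordinary characters.
\end{cor}

We do not claim that $\iota$ is canonical or preserves blocks, and Theorem~\ref{thm:main} does not settle any of the local--global conjectures. Its proof uses the classification of finite simple groups.

As in \cite{FW26}, a theorem of Conlon converts isomorphisms of permutation modules into isomorphisms of sets. We apply it to the full generalized decomposition matrix, which is invertible modulo every prime other than $p$. This requires no basic set, so it works at bad and defining primes. We also refine Conlon's argument so that it detects cohomology classes. A second argument, in characteristic $p$, treats extensions by the product of a $p$-group and a cyclic group. Only the simple groups of types $\ty A$, $\ty D_4$ and $\ty E_6$ escape these two arguments. For them we use the $A(\infty)$ condition and its Brauer version from \cite{FW26}.

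The paper is organized as follows. Section~\ref{sec:perm} collects the facts on permutation modules, and Section~\ref{sec:red} reduces the problem to simple groups. Section~\ref{sec:small} contains the two general arguments. Sections~\ref{sec:A} and~\ref{sec:DE} treat the remaining groups of Lie type, and Section~\ref{sec:proofs} completes the proofs.

\section{Some results on permutation modules}\label{sec:perm}

All groups and sets with group actions are finite, except for algebraic groups. We write $\cW^Q$ for the set of fixed points of $Q$ on $\cW$. A \emph{decorated $\Gamma$-set} is a $\Gamma$-set $\cW$ together with classes $\kappa(x)\in\rH^2(\Gamma_x,\CC^\times)$, for $x\in\cW$, that are compatible with conjugation. For $Q\le\Gamma$ and $\alpha\in\rH^2(Q,\CC^\times)$ put
\[\cW^{Q,\alpha}=\{x\in\cW^Q\mid\kappa(x)|_Q=\alpha\}.\]
With trivial decorations, the next lemma is Burnside's criterion.

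\begin{lem}\label{lem:marks}
Let $\cW_1,\cW_2$ be decorated $\Gamma$-sets on which $N\trianglelefteq\Gamma$ acts trivially. If $|\cW_1^{Q,\alpha}|=|\cW_2^{Q,\alpha}|$ for all $Q\ge N$ and all $\alpha$, then there is an equivariant bijection $\cW_1\to\cW_2$ preserving $\kappa$.
\end{lem}

\begin{proof}
Among the points of both sets, choose $x$ with stabilizer $Q$ of largest order. The other set contains a $Q$-fixed point $y$ with $\kappa(y)|_Q=\kappa(x)$, and its stabilizer is $Q$ by maximality. Match the orbits of $x$ and $y$, remove them, and use induction.
\end{proof}

Let $\FF$ be an algebraically closed field of characteristic $\ell$ and let $P\le\Gamma$ be an $\ell$-subgroup. The Brauer quotient $M\mapsto M(P)$ is an additive functor from $\FF\Gamma$-modules to $\FF\N_\Gamma(P)$-modules \cite{Br85}. For a permutation module, $(\FF\cW)(P)=\FF\cW^P$, and the natural map $(\FF\cW)^P\to\FF\cW^P$ discards the coefficients of the points that are not fixed.

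A group $Q$ is \emph{$\ell$-hypoelementary} if $Q/\rO_\ell(Q)$ is cyclic.

\begin{lem}[Conlon \cite{Co68}]\label{lem:Conlon}
If $Q$ is $\ell$-hypoelementary and $\FF\cW_1\cong\FF\cW_2$ as $\FF Q$-modules, then $|\cW_1^Q|=|\cW_2^Q|$.
\end{lem}

\begin{proof}
Take Brauer quotients at $\rO_\ell(Q)$, and evaluate their Brauer characters at a generator of $Q/\rO_\ell(Q)$.
\end{proof}

For a group $L$, let $\Sigma(L)$ be the set of $L$-classes of pairs $(u,\vhi)$, where $u\in L$ is a $p$-element and $\vhi\in\IBr(\C_L(u))$. The pairs with $u=1$ form a copy of $\IBr(L)$. Automorphisms of $L$ act on $\Sigma(L)$, and so do linear characters of $p'$-order, by multiplication on $\vhi$. If $\nu$ is a linear character of a central $p'$-subgroup, then $\Sigma(L\mid\nu)$ denotes the set of classes with $\vhi$ lying over $\nu$.

\begin{lem}\label{lem:delta}
Suppose that $\ell\ne p$. Reduction of the generalized decomposition numbers modulo a prime above $\ell$ gives an isomorphism
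\[\delta_L\colon\FF\Irr(L)\to\FF\Sigma(L),\qquad \chi\mapsto\sum_{(u,\vhi)}d^u_{\chi\vhi}\,(u,\vhi).\]
It commutes with automorphisms and with multiplication by linear characters of $p'$-order, and it maps $\FF\Irr(L\mid\nu)$ onto $\FF\Sigma(L\mid\nu)$.
\end{lem}

\begin{proof}
The matrix $(d^u_{\chi\vhi})$ is square and has algebraic integer entries. Its conjugate transpose times itself is block diagonal, the blocks being the Cartan matrices of the groups $\C_L(u)$ \cite[Chap.~5]{Na98}. The determinants of these are powers of $p$, so $\delta_L$ is invertible. The other assertions follow from the defining equation $\chi(uy)=\sum_\vhi d^u_{\chi\vhi}\vhi(y)$, for $p$-regular $y\in\C_L(u)$.
\end{proof}

\section{Reduction to simple groups}\label{sec:red}

Let $G\trianglelefteq A$, and let $\rho$ afford $\theta\in\Irr(G)\cup\IBr(G)$. A projective representation $\cP$ of $A_\theta$ is \emph{associated} with $\theta$ if $\cP(ga)=\rho(g)\cP(a)$, $\cP(ag)=\cP(a)\rho(g)$ and $\cP(g)=\rho(g)$ for $g\in G$ and $a\in A_\theta$. Its factor set is inflated from $A_\theta/G$ and represents $c_A(\theta)$; see \cite[Chap.~11]{Is76} and \cite[Chap.~8]{Na98}.

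Let $S$ be a non-abelian simple group and let $\hS$ be its universal $p'$-covering group, on which $\Aut(S)$ acts. Let $\rho$ afford $\theta\in\Irr(\hS)\cup\IBr(\hS)$. For $a\in\Aut(S)_\theta$ there is a matrix $T_a$, unique up to scalars, with $T_a\rho(g)T_a^{-1}=\rho(a(g))$ for all $g\in\hS$. The map $a\mapsto T_a$ is a projective representation, and we denote its class by
\[\kappa(\theta)\in\rH^2(\Aut(S)_\theta,\CC^\times).\]
Thus $\Irr(\hS)$ and $\IBr(\hS)$ are decorated $\Aut(S)$-sets. The restriction of $\kappa(\theta)$ to $S$ corresponds to the central character of $\theta$ under the isomorphism $\rH^2(S,\CC^\times)_{p'}\cong\Irr(\Z(\hS))$.

\begin{defn}
For $\nu\in\Irr(\Z(\hS))$, the pair $(S,\nu)$ is \emph{liftable} if there is an $\Aut(S)_\nu$-equivariant injection $\IBr(\hS\mid\nu)\to\Irr(\hS\mid\nu)$ preserving $\kappa$.
\end{defn}

\begin{thm}\label{thm:red}
If all pairs $(S,\nu)$ are liftable, then Theorem~\ref{thm:main} holds.
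\end{thm}

\begin{proof}
We use induction on $|G:Z|$.

{\it Step 1}. Suppose that $G/\rO_p(G)$ is a $p'$-group. Send $\vhi$ to its unique lift $\chi$ that is trivial on $\rO_p(G)$. Taking determinants shows that the order of $c_A(\chi)$ divides $\chi(1)$ times the order of $\det\chi$, so it is prime to $p$. Hence $\chi$ extends to a central extension of $A_\chi$ by a cyclic $p'$-group which realizes $c_A(\chi)$. The reduction of this extension extends $\vhi$, and so $c_A(\vhi)=c_A(\chi)$. This covers the cases where $G/Z$ is trivial or an abelian chief factor of $A$.

{\it Step 2}. Suppose that $Z<N<G$ for some $N\trianglelefteq A$. Induction gives a map $\iota_N$ for $N$. Let $\theta$ represent an $A$-orbit on $\IBr(N)$, and put $\theta'=\iota_N(\theta)$ and $T=A_\theta=A_{\theta'}$. Choose projective representations $\cP,\cP'$ associated with $\theta,\theta'$ that have the same factor set $\alpha$, with values in a finite group $Z^*$ of $p'$-roots of unity.

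Let $T^*$ be a central extension of $T/N$ by $Z^*$, with a character $\zeta$ of $Z^*$, such that representations over $\zeta$ correspond to projective representations with factor set $\alpha^{-1}$. Let $G^*$ be the preimage of $G_\theta/N$. Tensoring with $\cP$ or $\cP'$ and then inducing to $G$ gives $T$-equivariant bijections
\[\IBr(G^*\mid\zeta)\to\IBr(G\mid\theta),\qquad\Irr(G^*\mid\zeta)\to\Irr(G\mid\theta').\]
If $\beta$ maps to $\psi$, then $T^*_\beta/G^*\cong A_\psi/G$. The same two operations turn a projective representation associated with $\beta$ into one associated with $\psi$, with the same factor set. So both bijections preserve the cohomology classes.

Since $|G^*:Z^*|<|G:Z|$, induction applies to $G^*\trianglelefteq T^*$. We obtain a $T$-equivariant injection $\IBr(G\mid\theta)\to\Irr(G\mid\theta')$ preserving the classes. Extend these maps $A$-equivariantly. The result is injective because $\iota_N$ is, and it respects characters of $Z$ because $\iota_N$ does.

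{\it Step 3}. There remains the case $G/Z\cong S^m$ with $S$ non-abelian simple. Choosing one injection for each $\Aut(S)$-orbit of characters $\nu$, we obtain an $\Aut(S)$-equivariant injection $\iota_S\colon\IBr(\hS)\to\Irr(\hS)$ preserving $\kappa$ and central characters. Its $m$-th power $\iota$ is equivariant under $\Aut(S^m)=\Aut(S)\wr\mathfrak S_m$.

After conjugation, the stabilizer of $\theta\in\IBr(\hS^m)$ is a product of groups $\Aut(S)_{\theta_i}\wr\mathfrak S_{m_i}$. Its projective representation attached to $\theta$ is built from those of the $\theta_i$ by taking tensor products and permuting the tensor factors. Its factor set is thus determined by theirs. Hence $\theta$ and $\iota(\theta)$ give the same class of $\Aut(S^m)_\theta$.

We have $G=[G,G]Z$, and $[G,G]$ is a quotient of $\hS^m$. The ordinary or Brauer characters of $G$ over a given $\zeta\in\Irr(Z)$ are therefore those of $\hS^m$ with a given central character. So $\iota$ induces an $A$-equivariant injection $\IBr(G\mid\zeta)\to\Irr(G\mid\zeta)$.

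Restrict associated projective representations of $\theta$ and $\iota(\theta)$ to a transversal of $Z$ in $A_\theta$. This gives projective representations of $A_\theta/Z$, whose classes are pulled back from $\Aut(S^m)_\theta$ and are therefore equal. As both characters lie over $\zeta$, the quotient of these two classes is the inflation of $c_A(\theta)c_A(\iota(\theta))^{-1}$. Inflation from $A_\theta/G$ to $A_\theta/Z$ is injective on $\rH^2(-,\CC^\times)$, since $G/Z$ is perfect. Thus $c_A(\theta)=c_A(\iota(\theta))$.
\end{proof}

\section{Stabilizers and extendibility for small quotients}\label{sec:small}

\begin{prop}\label{prop:hypo}
If $\Aut(S)_\nu/S$ is $\ell$-hypoelementary for some prime $\ell\ne p$, then $(S,\nu)$ is liftable.
\end{prop}

\begin{proof}
{\it Step 1}. We decorate $\Sigma(\hS)$. Consider $k\hS$-modules $V=\bigoplus_uV_u$ graded by the $p$-elements of $\hS$, with $gV_u=V_{gug^{-1}}$. The simple graded modules correspond to the elements $x=(u,\vhi)$ of $\Sigma(\hS)$, by induction from $\C_{\hS}(u)$. An element $a\in\Aut(S)_x$ is realized on the corresponding module by an operator $T_a$, unique up to scalars, which induces $a$ on $\hS$ and maps each $V_v$ to $V_{a(v)}$. This defines $\kappa(x)$, extending the decoration of $\IBr(\hS)$.

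It suffices to prove that $\cW_1=\Irr(\hS\mid\nu)$ and $\cW_2=\Sigma(\hS\mid\nu)$ are isomorphic decorated sets. By Lemma~\ref{lem:marks}, we must show that $|\cW_1^{X,\alpha}|=|\cW_2^{X,\alpha}|$ for $S\le X\le\Aut(S)_\nu$ and $\alpha\in\rH^2(X,\CC^\times)$. We may assume that $\alpha|_S$ corresponds to $\nu$, since otherwise both sets are empty.

{\it Step 2}. Put $P/S=\rO_\ell(X/S)$. As $S$ is perfect, the kernel of restriction from $X$ to $S$ on $\rH^2(-,\CC^\times)$ is $\rH^2(X/S,\CC^\times)$, and likewise for $P$. The Sylow subgroups of $X/S$ for primes other than $\ell$ are cyclic. So $\rH^2(X/S,\CC^\times)$ is an $\ell$-group and embeds in $\rH^2(P/S,\CC^\times)$. It follows that $\alpha$ has order prime to $p$ and is determined by $\alpha|_P$. Hence
\[\cW_i^{X,\alpha}=\bigl(\cW_i^{P,\alpha|_P}\bigr)^{X/P}.\]

{\it Step 3}. Realize $\alpha|_P$ by a central extension $P^*$ of $P$ by a cyclic $p'$-group with a faithful character $\zeta$. Let $S^*$ be the preimage of $S$. The unique lift $\hS\to S^*$ of the covering map identifies $\cW_1$ with $\Irr(S^*\mid\zeta)$ and $\cW_2$ with $\Sigma(S^*\mid\zeta)$. Every $p$-element of $P^*$ lies in $S^*$. Restricting characters and graded modules therefore gives a commutative square
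\[\begin{array}{ccc}
\FF\Irr(P^*\mid\zeta)&\xrightarrow{\ \delta\ }&\FF\Sigma(P^*\mid\zeta)\\
\downarrow&&\downarrow\\
\FF\cW_1&\xrightarrow{\ \delta\ }&\FF\cW_2,
\end{array}\]
where $\FF$ has characteristic $\ell$. The rows are isomorphisms by Lemma~\ref{lem:delta}.

A basis element in the top row restricts to $e$ times the sum of a $P$-orbit. Here $e$ is a power of $\ell$, being the degree of an irreducible projective representation of an $\ell$-group in characteristic $0$ or $p$. A $P$-fixed point $x$ occurs with $e=1$ exactly when $\kappa(x)|_P=\alpha|_P$. So the image of the $i$-th vertical map in the Brauer quotient $(\FF\cW_i)(P/S)$ is $\FF\cW_i^{P,\alpha|_P}$.

The lower map $\delta$ is $X/S$-equivariant. It thus induces an isomorphism between these two permutation modules for the cyclic $\ell'$-group $X/P$. Comparing their Brauer characters and using Step 2 gives the required equality.
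\end{proof}

The next proof uses the function $g\mapsto\vhi(g_{p'})$, where $g_{p'}$ is the $p'$-part of $g$. For a Brauer character $\vhi$ this is a generalized character $\widehat\vhi$ \cite[Lemma~2.15]{Na98}. The same device appears in \cite[Lemma~3.4]{FW26}, following Dade and Gagola.

\begin{prop}\label{prop:PC}
Let $G\trianglelefteq A$ with $A/G=P\times C$, where $P$ is a $p$-group and $C$ is a cyclic $p'$-group. Let $\nu$ be a linear character of a $p'$-subgroup of $G\cap\Z(A)$. Then there is an $A$-equivariant injection $\iota\colon\IBr(G\mid\nu)\to\Irr(G\mid\nu)$ such that each $\vhi$ and its image $\iota(\vhi)$ both extend to $A_\vhi$.
\end{prop}

\begin{proof}
Every Brauer character of $G$ extends to its stabilizer, since the Sylow subgroups of $A/G$ are cyclic or $p$-groups \cite[Thms.~8.11, 8.12, 8.29]{Na98}. Write $\cX=\IBr(G\mid\nu)$ and $\cY=\Irr(G\mid\nu)$. Fix $X\ge G$, with $X/G=P_1\times C_1$, and let $\cY(X)$ be the set of $\chi\in\cY$ that extend to $X$. Put $W=\N_A(X)/X=P'\times C'$, where $P'$ is a $p$-group and $C'=C/C_1$.

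We claim that $k\cX^X$ is a direct summand of $k\cY(X)$ as a $kW$-module. Let $L/G=C_1$, with generator $Gc$, and let $R$ be the ring generated by the $|A|$-th roots of unity. Let $M$ be the $R$-span of the restrictions to the coset $Gc$ of the characters in $\Irr(L\mid\nu)$. Define $M^0$ in the same way from $\IBr(L\mid\nu)$ and the $p$-regular elements of $Gc$.

An irreducible ordinary or Brauer character of $L$ whose restriction to $G$ is reducible vanishes on $Gc$. Choosing one extension to $L$ of each member of $\cY^L$, respectively $\cX^L$, therefore gives a basis of $M$, respectively $M^0$. The stabilizer of such a member acts on its extensions through a homomorphism to $\Irr(C_1)$. This homomorphism is trivial on $p$-elements. It is also trivial on the part of the stabilizer coming from $C$, since invariant characters extend over cyclic quotients. So the extensions can be chosen equivariantly, and $M\cong R\cY^L$ and $M^0\cong R\cX^L$.

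Restriction to $p$-regular elements is an $A$-map $M\to M^0$. It has the equivariant section $s(f)(g)=f(g_{p'})$, which is defined because $g_{p'}\in Gc$ whenever $g\in Gc$. Tensoring with $k$ and taking Brauer quotients at $P_1$, we obtain a split injection $\bar s\colon k\cX^X\to k\cY^X$.

For $\vhi\in\cX^X$, the chosen extension to $L$ extends further to a Brauer character $\psi$ of $X$. Its image under $s$ is the restriction of the generalized character $\widehat\psi$ of $X$. An $X$-invariant irreducible character of $L$ that does not extend to $X$ has multiplicity divisible by $p$ in $\widehat\psi|_L$, because $X/L$ is a $p$-group. Hence $\bar s$ maps into $k\cY(X)$, and the claim follows.

Let $\eta$ be a faithful linear character of $C'$. The multiplicity of the indecomposable module $kP'\otimes\eta$ in a permutation $kW$-module is the number of regular orbits. Thus $W$ has at least as many regular orbits on $\cY(X)$ as on $\cX^X$. Since $A/G$ is nilpotent, an $X$-fixed point lies in a regular $W$-orbit exactly when its stabilizer in $A$ is $X$. We can therefore match orbits separately for each conjugacy class of stabilizers $X$.
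\end{proof}

\begin{cor}\label{cor:small}
Suppose that $Q=\Aut(S)_\nu/S$ is the direct product of a $2$-group and a cyclic group of odd order. If $p=2$, suppose also that $\nu=1$ or that $Q$ is a $2$-group. Then $(S,\nu)$ is liftable.
\end{cor}

\begin{proof}
For odd $p$ use Proposition~\ref{prop:hypo} with $\ell=2$. Let $p=2$. Then the class of $S$ given by $\nu$ is the restriction of a class of $\Aut(S)_\nu$ of odd order. This is clear if $\nu=1$, and if $Q$ is a $2$-group a suitable power of the corestriction will do. Apply Proposition~\ref{prop:PC} to the corresponding central extension of $\Aut(S)_\nu$ and the preimage of $S$. Since $\vhi$ and $\iota(\vhi)$ both extend to their common stabilizer, $\kappa(\vhi)=\kappa(\iota(\vhi))$.
\end{proof}

\section{Linear and unitary groups}\label{sec:A}

In this section and the next, $S$ is a simple group of Lie type over $\FF_q$, where $q=r^f$ with $r$ prime. The pair $(G,\tG)$ is one of the following.
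\begin{enumerate}[\rm(1)]
\item $(\SL_n^\eps(q),\GL_n^\eps(q))$ with $n\ge3$, where $\eps=-1$ denotes the unitary groups, and $S=G/\Z(G)$.
\item $(S,H)$, where $H$ is the adjoint group of type $\ty D_4$, $\ty E_6$ or ${}^2\ty E_6$ with socle $S$.
\end{enumerate}
Let $D$ be the group of field and graph automorphisms, so that $(\tG\rtimes D)/\Z(\tG)\cong\Aut(S)$. Write $F_r$ for the standard field automorphism and $\gamma$ for a graph automorphism of order $2$. Put $\Lambda=\Lin(\tG/G)$ and $\Gamma=\Lambda_{p'}\rtimes D$. The group $\Gamma$ acts on $\Irr(\tG)$, $\IBr(\tG)$ and $\Sigma(\tG)$.

\begin{thm}\label{thm:Ainf}
Every $\theta\in\Irr(G)\cup\IBr(G)$ extends to $\tG_\theta$. It has a $\tG$-conjugate $\theta_0$ which extends to $G\rtimes D_{\theta_0}$ and satisfies $(\tG D)_{\theta_0}=\tG_{\theta_0}D_{\theta_0}$.
\end{thm}

For ordinary characters, the first assertion is due to Lusztig \cite{Lu88}, and the second is the $A(\infty)$ theorem \cite{CS17,CS19,Sp25}. For Brauer characters they follow by \cite[Thms.~3.5 and~4.1]{FW26}. In case (2) we apply these results to the characters of the simply connected group that are trivial on its center.

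The following lemma adapts Sp\"ath's criterion \cite[Thm.~2.12]{Sp12}. We regard the central character of an irreducible Brauer character as an ordinary character of $p'$-order.

\begin{lem}\label{lem:crit}
Let $\cX\subseteq\IBr(\tG)$ be $\Gamma$-stable and let $\Omega\colon\cX\to\Irr(\tG)$ be a $\Gamma$-equivariant injection. Assume that:
\begin{enumerate}[\rm(a)]
\item $\Omega$ preserves central characters;
\item the constituents of $\psi|_G$ and of $\Omega(\psi)|_G$ have the same stabilizer in $\tG$, for every $\psi\in\cX$;
\item $\Omega(\psi)$ and $\Omega(\psi')$ are $\Lambda$-conjugate only if $\psi$ and $\psi'$ are $\Lambda_{p'}$-conjugate.
\end{enumerate}
Then there is an $\Aut(S)$-equivariant injection, preserving $\kappa$, from the set of irreducible Brauer characters of $G$ below $\cX$ to the set of irreducible characters of $G$ below $\Omega(\cX)$. Conditions {\rm(b)} and {\rm(c)} are automatic if $p\nmid|\Lambda|$.
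\end{lem}

\begin{proof}
From each $\tG D$-orbit of Brauer characters below $\cX$, choose $\vhi_0$ as in Theorem~\ref{thm:Ainf}. Choose $\psi\in\cX$ above $\vhi_0$, and then $\chi_0$ below $\Omega(\psi)$ as in Theorem~\ref{thm:Ainf}. The group $D_{\vhi_0}$ is the stabilizer of the $\Lambda_{p'}$-orbit of $\psi$, and $D_{\chi_0}$ is the stabilizer of the $\Lambda$-orbit of $\Omega(\psi)$. By (b) and (c), $\vhi_0$ and $\chi_0$ have the same stabilizer $\tG_0D_0$, and $\vhi_0\mapsto\chi_0$ extends to an equivariant injection.

Let $\rho_1$ afford the Clifford correspondent $\vhi_1$ of $\psi$ on $\tG_0$. Let $\rho_2$ afford an extension of $\vhi_0$ to $GD_0$, with $\rho_1|_G=\rho_2|_G$. For $d\in D_0$ we have
\[\rho_2(d)\rho_1(g)\rho_2(d)^{-1}=\mu_d(g)\rho_1(d(g)),\]
where $\mu_d\in\Lin(\tG_0/G)$ is the unique character of $p'$-order with $\vhi_1=\mu_d\cdot(\vhi_1\circ d)$. The projective representation $gd\mapsto\rho_1(g)\rho_2(d)$ has factor set $(gd,g'd')\mapsto\mu_d(g')$.

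If $\lambda\in\Lambda_{p'}$ extends $\mu_d$, then $\psi=\lambda\cdot(\psi\circ d)$, so $\Omega(\psi)$ satisfies the same equation. Hence the construction applied to $\chi_0$ produces the same characters $\mu_d$. The two projective representations thus have the same factor set, and by (a) they take the same scalar values on $\Z(\tG)$. This gives $\kappa(\vhi_0)=\kappa(\chi_0)$.

Finally, suppose that $p\nmid|\Lambda|$. Then (c) follows from equivariance. The stabilizer in (b) is the common kernel of the stabilizer in $\Lambda$ of $\psi$, respectively $\Omega(\psi)$, so (b) holds too.
\end{proof}

For the rest of this section we are in case (1). Put $\Theta=\overline\FF_q^\times$. We identify both $\Lambda$ and $\Irr(\Z(\tG))$ with the subgroup of order $q-\eps$ in $\Theta$. The irreducible characters $\chi_\mu$ of $\GL_n^\eps(q)$ are labelled by the functions $\mu$ from $\Theta$ to partitions such that
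\[\mu(x^{\eps q})=\mu(x),\qquad\sum_x|\mu(x)|=n.\]
The central character of $\chi_\mu$ is $\prod_xx^{|\mu(x)|}$. On the labels, $\Lambda$ acts by translation of $\Theta$, while $F_r$ and $\gamma$ act through $x\mapsto x^r$ and $x\mapsto x^{-1}$; see \cite{FS82,CS17}.

\begin{prop}\label{prop:Anon}
If $p\ne r$, the hypotheses of Lemma~\ref{lem:crit} can be satisfied with $\cX=\IBr(\tG)$.
\end{prop}

\begin{proof}
We use the following result of Kleshchev--Tiep \cite[Thm.~1.1]{KT09} and, for unitary groups, Denoncin \cite{De17}. The members $\vhi_\mu$ of $\IBr(\tG)$ are labelled $\Gamma$-equivariantly by the functions $\mu$ as above that are supported on $p'$-elements, with central characters given by the same formula. After transposing all partitions if necessary, the number of constituents of $\vhi_\mu|_G$ is $m(\mu)\,|(\Lambda_{p'})_\mu|$. Here $m(\mu)$ is the $p$-part of the greatest common divisor of $q-\eps$ and all parts of all $\mu(x)$.

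Our map is a variant of their construction of basic sets. Put $m=m(\mu)$ and
\[R_m=\{y\in\Theta\mid y^m=(-1)^{m-1}\}.\]
This is a set of $p$-elements with product $1$. It is a coset of the subgroup of order $m$ in $\Lambda$, and it is stable under $D$ and under $y\mapsto y^{\eps q}$. For a $p'$-element $x$ and $y\in R_m$, let $\mu^*(xy)$ be the partition obtained by dividing each part of $\mu(x)$ by $m$. Let $\mu^*$ be empty elsewhere, and set $\Omega(\vhi_\mu)=\chi_{\mu^*}$.

This map is $\Gamma$-equivariant and preserves central characters. The $\Lambda$-orbit of $\mu^*$ determines $m$ and the $\Lambda_{p'}$-orbit of $\mu$, and $\mu^*$ itself determines $\mu$. The stabilizer of $\mu^*$ in $\Lambda$ has order $m\,|(\Lambda_{p'})_\mu|$. So $\vhi_\mu|_G$ and $\chi_{\mu^*}|_G$ have equally many constituents, which gives (b) because $\tG/G$ is cyclic.
\end{proof}

\begin{prop}\label{prop:Adef}
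If $p=r$, there is a $\Gamma$-equivariant bijection $\Sigma(\tG)\to\Irr(\tG)$ preserving central characters. In particular, the hypotheses of Lemma~\ref{lem:crit} can be satisfied with $\cX=\IBr(\tG)$.
\end{prop}

\begin{proof}
Let $\Gamma=\Lambda\rtimes D$ act on $\cY_n=\Irr(\GL_n^\eps(q))$ and $\Sigma_n=\Sigma(\GL_n^\eps(q))$ for every $n\ge1$. By Lemma~\ref{lem:marks}, it suffices to show that each $Q\le\Gamma$ has equally many fixed points in $\cY_n$ and $\Sigma_n$ with any given central character.

A unipotent element $u$ with $a_i$ Jordan blocks of size $i$ has $\C_{\tG}(u)/\rO_p(\C_{\tG}(u))\cong\prod_i\GL^\eps_{a_i}(q)$. Thus
\[\Sigma_n=\coprod_{\sum ia_i=n}\ \prod_i\IBr(\GL^\eps_{a_i}(q)).\]
Here $D$ acts factorwise, $\lambda\in\Lambda$ acts on the $i$-th factor as $\lambda^i$, and the central character is the product of those of the factors. For $a\ge1$, the group $\Lambda$ acts freely on $\IBr(\GL_a^\eps(q))$, since these characters remain irreducible on $\SL_a^\eps(q)$.

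{\it Step 1}. Let $K=Q\cap\Lambda$, of order $m$. The $K$-fixed points of $\Sigma_n$ are those for which all block sizes are divisible by $m$. The $K$-fixed labels $\mu$ are those that factor through the map
\[\Theta\to\Theta,\qquad x\mapsto\prod_{z\in K}xz.\]
Both fixed point sets are therefore empty unless $m\mid n$, and then we obtain bijections $\Sigma_n^K\to\Sigma_{n/m}$ and $\cY_n^K\to\cY_{n/m}$. They preserve central characters and are equivariant along the endomorphism $\lambda d\mapsto\lambda^md$ of $\Gamma$. The image of $Q$ under this endomorphism meets $\Lambda$ trivially. So we may assume that $Q\cap\Lambda=1$.

{\it Step 2}. Now $Q$ embeds in $D$, which is $C_f\times C_2$ or $C_{2f}$. If $p$ is odd or $Q$ is cyclic, then $Q$ is $\ell$-hypoelementary for some $\ell\ne p$, and Lemmas~\ref{lem:Conlon} and~\ref{lem:delta} apply.

Suppose that $p=2$ and $Q$ is not cyclic. Then $\eps=1$, and $\gamma$ inverts the group $\Lambda$ of odd order. After conjugation we have $\gamma\in Q$. Hence $Q\le\C_\Gamma(\gamma)=D$ and $Q=\langle\gamma,F_0\rangle$, where $F_0$ is the field automorphism with fixed field $\FF_{q_0}$, say. All fixed points have trivial central character.

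A $Q$-fixed label $\mu$ is specified by giving, for each $i$, the monic polynomial in which $x$ is a root as often as $i$ is a part of $\mu(x)$. This is a palindromic polynomial over $\FF_{q_0}$, of degree $a_i$ say, and there are $q_0^{\lfloor a_i/2\rfloor}$ such polynomials. On the other side, $\SL_a(q)$ has $q_0^{\lfloor a/2\rfloor}$ restricted highest weights that give $Q$-invariant modules. Each of these modules has exactly one $\gamma$-invariant extension to $\GL_a(q)$, which is then $Q$-invariant. So both sets have $\sum\prod_iq_0^{\lfloor a_i/2\rfloor}$ fixed points.
\end{proof}

\section{Groups of types $\ty D_4$ and $\ty E_6$}\label{sec:DE}

We are now in case (2). Write $H=\bH^F$ and $\Delta=H/S$. In types $\ty E_6$ and ${}^2\ty E_6$ we assume that $|\Delta|=3$, and in type ${}^2\ty E_6$ we also assume that $p=3$. Then $D=D_1\times C$, where $C$ is cyclic and centralizes $\Delta$, and $D_1$ is the group of graph automorphisms. Thus $D_1=\langle\gamma\rangle$ in types $\ty E_6$ and ${}^2\ty E_6$, and $D_1=\langle\gamma,\tau\rangle\cong\mathfrak S_3$ in type $\ty D_4$, with $\tau$ a triality. In type $\ty E_6$, the group $C$ is generated by $F_r$ or $\gamma F_r$.

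The dual group $\bH^*$ is simply connected, so its semisimple elements have connected centralizers, and $\Lambda\cong\Z(\bH^*)^F$. We use a Jordan decomposition of characters that is compatible with $\Lambda$ and $D$; see \cite[Thm.~7.1]{DM90} and \cite[Thm.~3.1]{CS13}. The stabilizer of a Lusztig series $\cE(H,s)$ then acts on it as it acts, through automorphisms of $\C_{\bH^*}(s)$, on the unipotent characters of $\C_{\bH^*}(s)^F$.

By Lusztig's results \cite[Thm.~2.5]{Ma08}, automorphisms fix all unipotent characters in types $\ty A_n$, $\ty D_5$, $\ty E_6$ and their twisted forms, and in types ${}^2\ty D_4$ and ${}^3\ty D_4$. On the $14$ unipotent characters of split $\ty D_4$ they act through $\mathfrak S_3$, with eight fixed points and two orbits of length three.

\begin{lem}\label{lem:rigid}
Let $K$ be either $\Lambda$, assumed non-trivial, or $\langle\tau\rangle$. If the class of $s$ is $K$-stable, then it is $D_1$-stable, and the $K$-invariant characters in $\cE(H,s)$ have pairwise distinct degrees. Hence every $K$-invariant irreducible character of $H$ is $D_1$-invariant. For $K=\langle\tau\rangle$, the number of $K$-invariant characters in $\cE(H,s)$ depends only on the root system of $\C_{\bH^*}(s)$.
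\end{lem}

\begin{proof}
The class of $s$ is represented by a unique point of the closed fundamental alcove. The walls containing this point give simple roots for $\C_{\bH^*}(s)$, and $\Lambda$ and $D_1$ act by symmetries of the extended Dynkin diagram; see \cite[\S3]{Bo05}. In each case a point fixed by $K$ is fixed by $D_1$, as one sees from its barycentric coordinates.

If $K$ is a Klein four group, the centralizer is a torus or has type $\ty A_1$ or $\ty A_1^4$. In the last case $K$ is transitive on the factors. The only invariant unipotent characters are the trivial and Steinberg characters.

If $|K|=3$, the centralizer is a torus or has type $\ty A_1$, $\ty A_2$, $\ty A_1^3$, $\ty A_1^4$, $\ty A_2^3$ or $\ty D_4$. In the last four cases $K$ cyclically permutes three factors or acts as a triality, and the action of $F$ on the diagram commutes with it. The numbers of invariant unipotent characters are $1$, $2$, $3$, $2$, $4$, $3$, $8$, respectively. Their degrees are distinct. For example, they are $1,q,q^3,q^4$ in type $\ty A_1^4$; for $\ty D_4(q)$ and ${}^3\ty D_4(q)$ see \cite[\S\S13.8, 13.9]{Ca85}.

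Finally, $D_1$ normalizes $K$ and preserves degrees, so it fixes each $K$-invariant character in the series.
\end{proof}

Say that a $\Gamma$-set has property $(*)$ if $D_1$ fixes every point fixed by $\Lambda_{p'}$, when $\Lambda_{p'}\neq1$, and also every point fixed by $\tau$, in type $\ty D_4$. By Lemma~\ref{lem:rigid}, $\Irr(H)$ has property $(*)$.

\begin{lem}\label{lem:star}
Let $K=\langle\tau\rangle$ in type $\ty D_4$, and $K=\Lambda_{p'}$ otherwise. Let $\cW_1,\cW_2$ be $\Gamma$-sets, where $\cW_1$ has property $(*)$, and suppose that $|\cW_1^Q|=|\cW_2^Q|$ for all $2$-hypoelementary subgroups $Q$. Then $\cW_1\cong\cW_2$ in each of the following cases:
\begin{enumerate}[\rm(1)]
\item $\cW_2$ has property $(*)$, and $|\cW_1^{K\times C'}|=|\cW_2^{K\times C'}|$ for all $C'\le C$;
\item $|\cW_1^Q|=|\cW_2^Q|$ for all $3$-hypoelementary subgroups $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
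(1) Let $Q\le\Gamma=(\Lambda_{p'}\rtimes D_1)\times C$, with projection $C'$ to $C$. If $1\ne\Lambda_{p'}\le Q$, then $(*)$ gives $\cW_i^Q=\cW_i^{\Lambda_{p'}\times C'}$, and this subgroup is covered by the hypotheses.

Otherwise $Q$ is $2$-hypoelementary, unless we are in type $\ty D_4$, $Q$ is not cyclic, and the image of $Q$ in $D_1$ contains $\tau$. In that case $Q\cap\Lambda=1$, and the image of $Q$ in $D_1\times C$ contains $\langle\tau\rangle\times1$. After conjugation we have $\tau\in Q\le D$, and $(*)$ gives $\cW_i^Q=\cW_i^{K\times C'}$. Now apply Lemma~\ref{lem:marks}.

(2) Property $(*)$ is expressed by the equalities $|\cW^{\Lambda_{p'}}|=|\cW^{\Lambda_{p'}\langle\sigma\rangle}|$, for involutions $\sigma\in D_1$, and $|\cW^\tau|=|\cW^{D_1}|$. All groups occurring here are $2$- or $3$-hypoelementary, as are the groups $K\times C'$. So (1) applies.
\end{proof}

\begin{prop}\label{prop:DEnon}
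If $p\ne r$, there is a $\Gamma$-equivariant injection $\Omega\colon\IBr(H)\to\Irr(H)$ whose image lies in the union of the series $\cE(H,s)$ with $s$ of order prime to $p$.
\end{prop}

\begin{proof}
For a semisimple $p'$-element $s\in\bH^{*F}$, the union of the series $\cE(H,st)$, over the $p$-elements $t\in\C_{\bH^*}(s)^F$, is a union of blocks \cite{BM89}. Let $\IBr_s$ be its set of irreducible Brauer characters. Write $\chi^0$ for the restriction of $\chi$ to $p$-regular elements. We say that a reductive group has type $\ty A$ if all its simple factors do.

{\it Step 1}. We adapt the spanning argument of Geck and Hiss \cite{GH91}. Let $\chi\in\cE(H,st)$, put $\bM=\C_{\bH^*}(st)$, and let $\bL^*$ be the smallest Levi subgroup containing $\bM$.

Suppose first that $t\in\Z(\bL^*)$. Then $\chi=\pm R_\bL^\bH(\hat t\psi)$ for some $\psi\in\cE(\bL^F,s)$, where $\hat t$ is a linear character of $p$-power order. Lusztig induction commutes with restriction to $p$-regular elements \cite[Prop.~9.6]{CE04}. Hence $\chi^0=\pm R_\bL^\bH(\psi)^0\in\ZZ\cE(H,s)^0$.

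Otherwise $\bM\ne\bL^*$. The extended Dynkin diagrams show that $\bM$ then has type $\ty A$, that $\bL^*$ has type $\ty D_4$, $\ty D_5$ or $\ty E_6$, and that $st$ has order $2$ or $3$ modulo $\Z(\bL^*)$. As $t$ is not central in $\bL^*$, the element $s$ is central, so $\C_{\bH^*}(s)$ does not have type $\ty A$. Since $\bM$ has type $\ty A$, the character $\chi$ is uniform. Thus $\chi^0$ is a rational combination of the functions $R_\bT^\bH(\hat s)^0$.

Therefore $\cE(H,s)^0$ spans $\QQ\IBr_s$, and it spans $\ZZ\IBr_s$ if $\C_{\bH^*}(s)$ has type $\ty A$. Moreover, $\chi\mapsto\chi^0$ is injective on the uniform functions in $\QQ\cE(H,s)$. Indeed, extending $R_\bT^\bH(\hat s)^0$ by zero, we have
\[\langle R_\bT^\bH(\hat s)^0,R_{\bT'}^\bH(\hat s)\rangle=|\bT^F|_p^{-1}\langle R_\bT^\bH(\hat s),R_{\bT'}^\bH(\hat s)\rangle.\]

{\it Step 2}. If $\C_{\bH^*}(s)$ has type $\ty A$, all members of $\cE(H,s)$ are uniform, so they form a basic set. Take the unions of the $\cE(H,s)$ and of the $\IBr_s$ over all such $s$. The decomposition matrix between these two $\Gamma$-sets is invariant and unimodular. By Lemmas~\ref{lem:Conlon} and~\ref{lem:star}(2), they are isomorphic.

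{\it Step 3}. For the other $s$, the derived group of $\C_{\bH^*}(s)$ is simple of type $\ty D_4$, $\ty D_5$ or $\ty E_6$. Let $\bar\Gamma$ be the group induced on $\cE(H,s)$ by its stabilizer in $\Gamma$. By Step 1, $\bar\Gamma$ acts on $\IBr_s$ and $|\IBr_s|\le|\cE(H,s)|$. So there is an equivariant injection if $\bar\Gamma=1$.

If $\bar\Gamma\neq1$, the centralizer is split of type $\ty D_4$ and $\bar\Gamma\le\mathfrak S_3$. The uniform functions have codimension one in $\QQ\cE(H,s)$. They have a complement supported on the family with four members, all of which are fixed. So the permutation character on $\IBr_s$ is $\pi$ or $\pi-1$, where $\pi$ is the permutation character on $\cE(H,s)$.

For cyclic $\bar\Gamma$ this determines the action. For $\bar\Gamma=\mathfrak S_3$ it does too: $\pi$ does not contain the sign character, so there are two orbits of length three and all other points are fixed. In both cases $\IBr_s$ embeds in $\cE(H,s)$.
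\end{proof}

\begin{prop}\label{prop:DEdef}
If $p=r$, there is a $\Gamma$-equivariant injection $\IBr(H)\to\Irr(H)$.
\end{prop}

\begin{proof}
The group $H$ is split, of rank $n=4$ or $6$. We use two standard parametrizations by $\FF_q^n$, on which $F_r$ acts by Frobenius and $D_1$ by permuting coordinates.

First, the semisimple characters of $H$ correspond to the semisimple classes of $\bH^{*F}$, and these correspond to $\FF_q^n$ through the values of the fundamental characters \cite[Chaps.~3 and~8]{Ca85}. Here $z\in\Lambda$ multiplies the $i$-th coordinate by the value at $z$ of the $i$-th fundamental weight. Second, the irreducible Brauer characters of the simply connected group correspond to restricted weights in $\{0,\dots,q-1\}^n$. These correspond $D$-equivariantly to $\FF_q^n$ by $0\mapsto0$ and $a\mapsto\xi^a$ for $a>0$, where $\xi$ generates $\FF_q^\times$.

{\it Case 1: type $\ty D_4$ with $p=2$}. Here $H=S$ and $\Gamma=D$, and the two parametrizations give the injection.

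{\it Case 2: type $\ty D_4$ with $p$ odd}. We show that $\Sigma(H)\cong\Irr(H)$. By Lemmas~\ref{lem:Conlon} and~\ref{lem:delta}, the fixed point numbers agree for $2$-hypoelementary subgroups. For $p>3$ they also agree for $3$-hypoelementary subgroups, and Lemma~\ref{lem:star}(2) applies.

Let $p=3$. The part of $(*)$ concerning $\Lambda$ passes to $\Sigma(H)$, since it only involves $2$-groups. We determine $\Sigma(H)^\tau$. The $\tau$-stable unipotent classes of $\bH$ and the reductive parts of their centralizers are as follows \cite{LS12}:
\[\begin{array}{c|cccccc}
\text{Jordan type}&1^8&2^21^4&32^21&3^21^2&53&71\\\hline
\text{reductive part}&\bH&\ty A_1^3&\SL_2&\bT_2.2&1&1
\end{array}\]
In the second column $\tau$ permutes the three factors. In the fourth it acts without non-zero fixed vectors on the character lattice of the torus $\bT_2$. Only the fourth class splits, into two classes of $H$.

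In the first two columns, the subgroup generated by $p$-elements has a Klein four quotient on which $\tau$ acts non-trivially. So each $\tau$-invariant restricted weight gives exactly one $\tau$-invariant Brauer character, and these are all. In the fourth column, a $\tau$-invariant character must be trivial on the torus, which has order prime to $3$.

The columns therefore contribute $q^2$, $q$, $q$, $4$, $1$, $1$ points to $\Sigma(H)^\tau$, all fixed by $D_1$. A field automorphism $F_0$ with fixed field $\FF_{q_0}$ fixes $q_0^2+2q_0+6$ of them. This number is $|\Sigma(\bH^{F_0})^\tau|$, which equals $|\Irr(\bH^{F_0})^\tau|$ by Lemmas~\ref{lem:Conlon} and~\ref{lem:delta}.

By Lemma~\ref{lem:rigid}, a $\tau$-invariant character in $\cE(H,s)$ is $F_0$-invariant exactly when the class of $s$ is $F_0$-stable. The last assertion of that lemma then gives $|\Irr(H)^{\langle\tau,F_0\rangle}|=|\Irr(\bH^{F_0})^\tau|$. So Lemma~\ref{lem:star}(1) applies.

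{\it Case 3: type $\ty E_6$}. Number the nodes as in Bourbaki and put $I_0=\{1,3,5,6\}$. For a set $I$ of nodes let $\bL_I^*$ be the standard Levi subgroup of $\bH^*$. Curtis's classification of simple modules in defining characteristic \cite{Cu70} gives an isomorphism of $\Gamma$-sets
\[\IBr(H)\cong\coprod_I\Z(\bL_I^*)^F,\]
with $\Lambda$ acting by multiplication.

If $I\supseteq I_0$, then $\Z(\bL_I^*)$ is the direct product of $\Z(\bH^*)$ and a split torus of rank $6-|I|$ centralized by $\gamma$. These terms form a $\Gamma$-set $\Lambda\times\FF_q^2$, with $\gamma$ acting trivially on $\FF_q^2$. Let $\cX_1$ be the union of the other terms. For them, $\Z(\bL_I^*)$ is a torus, and the fundamental weights give an isogeny onto $\mathbb G_m^J$, where $J$ is the complement of $I$. Let $\cY_1\subseteq\FF_q^6$ be the set of points with a non-zero coordinate in $I_0$.

We claim that $\cX_1\cong\cY_1$. As $\Lambda$ acts freely on both sets, we need only compare the fixed points of subgroups $Q$ with $Q\cap\Lambda=1$.

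Suppose that $Q$ centralizes $\Lambda$. Then $Q=\langle\lambda d\rangle$, where $d\in C$ is induced by a Frobenius map with $d^j=F$, and $\lambda^j=1$. The fixed points of $\lambda d$ on $\Z(\bL_I^*)$ and on $\mathbb G_m^J$ are $F$-rational. For $d$-stable $I$, Lang's theorem shows that they are as numerous as the fixed points of $d$. These numbers agree for isogenous tori. Summing over $I$ gives $|\cX_1^Q|=|\cY_1^Q|$.

Suppose that $Q$ does not centralize $\Lambda$. Then we may conjugate it into $D$. A $Q$-invariant Brauer character of the simply connected group is trivial on the center, and it has a unique $Q$-invariant extension to $H$. Hence $|\cX_1^Q|=|(\FF_q^6)^Q|-|(\FF_q^2)^Q|=|\cY_1^Q|$. This proves the claim, so $\cX_1$ embeds in the set of semisimple characters.

It remains to embed $\Lambda\times\FF_q^2$ in the set of other characters. Consider the subgroup $\ty G_2$ of fixed points of triality in the standard Levi subgroup of type $\ty D_4$ of $\bH^*$. It is centralized by $\gamma$, and its $F$-stable semisimple classes form a copy of $\FF_q^2$. On its maximal torus, the $27$-dimensional character is three times the $7$-dimensional character plus six times the trivial one. So distinct classes of $\ty G_2$ remain distinct in $\bH^*$.

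These classes are not regular in $\bH^*$, since the maximal torus of $\ty G_2$ lies in a subsystem subgroup $\ty A_2$, which centralizes a subgroup $\ty A_2^2$. To each such class attach the regular character in its Lusztig series. This character is not semisimple.

A $\gamma$-stable class is either fixed by $\Lambda$ or is the only $\gamma$-stable class in a free $\Lambda$-orbit. At most one of our classes is fixed by $\Lambda$. Indeed, the eigenvalue $1$ has multiplicity at least nine, so in such a class each cube root of unity has multiplicity exactly nine. For this class use instead a unipotent character other than the trivial and Steinberg characters. The $\Lambda$-orbits of the chosen characters form the required copy of $\Lambda\times\FF_q^2$.
\end{proof}

\begin{thm}\label{thm:DE}
Under the assumptions of this section, $(S,1)$ is liftable.
\end{thm}

\begin{proof}
If $p\nmid|\Delta|$, combine Propositions~\ref{prop:DEnon} and~\ref{prop:DEdef} with Lemma~\ref{lem:crit}. So suppose that $\Delta$ is a non-trivial $p$-group; then $p\ne r$. We divide the characters of $S$ according to their stabilizers in $\Delta$ and treat the parts separately.

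{\it Step 1: invariant characters}. Let $\cX$ consist of the members of $\IBr(H)$ that restrict irreducibly to $S$, and let $\Omega$ be as in Proposition~\ref{prop:DEnon}. A non-trivial element of the $p$-group $\Lambda$ moves each character in the image of $\Omega$ into a series with $p$-singular label. So these characters restrict irreducibly to $S$, and no two of them are $\Lambda$-conjugate. Lemma~\ref{lem:crit} now handles the $\Delta$-invariant Brauer characters of $S$.

For the remaining steps put $Q_0=(\Delta\rtimes\langle\gamma\rangle)\times C$ in type $\ty D_4$, and $Q_0=\Delta\times C$ otherwise. This subgroup of $\Out(S)$ is the direct product of a $p$-group and a cyclic $p'$-group. Let $\iota_0\colon\IBr(S)\to\Irr(S)$ be the $Q_0$-equivariant injection given by Proposition~\ref{prop:PC}.

{\it Step 2: stabilizers of order two in type $\ty D_4$}. The normalizer of $\C_\Delta(\gamma)$ in $\Out(S)$ is $Q_0$. So a character whose stabilizer in $\Delta$ is $\C_\Delta(\gamma)$ has its full stabilizer inside $Q_0$. The restriction of $\iota_0$ to these characters extends to an $\Out(S)$-equivariant injection on their conjugates. All classes $\kappa$ involved are trivial.

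{\it Step 3: free $\Delta$-orbits}. A free orbit in $\Irr(S)$ lies below a $\Lambda$-invariant character of $H$, so it is $D_1$-stable by Lemma~\ref{lem:rigid}. We claim that free orbits in $\IBr(S)$ are $D_1$-stable too. In type $\ty D_4$ they are $\gamma$-stable, by the equivariance of $\iota_0$, and this holds for each involution $\gamma\in D_1$.

In the other types $p=3$, and we use the group $\Delta\langle\gamma\rangle\cong\mathfrak S_3$. The map $\vhi\mapsto\widehat\vhi$ splits the decomposition map, so $k\IBr(S)$ is a direct summand of $k\Irr(S)$. The multiplicity of the projective cover of the sign module in a permutation $k\mathfrak S_3$-module is the number of regular orbits. There are none in $\Irr(S)$, hence none in $\IBr(S)$. This proves the claim.

Thus $\iota_0$ induces a $D$-equivariant injection between the sets of free $\Delta$-orbits. By Theorem~\ref{thm:Ainf}, each free orbit $\mathcal O$ contains a character with stabilizer $D_{\mathcal O}$ in $\Out(S)$ that extends to $S\rtimes D_{\mathcal O}$. Match such characters for one orbit $\mathcal O$ in each $D$-orbit, and extend equivariantly. Again all classes $\kappa$ involved are trivial.
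\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:red}, it suffices to show that every pair $(S,\nu)$ is liftable. We use the classification, together with the outer automorphism groups and Schur multipliers listed in \cite[Thm.~2.5.12 and \S6.1]{GLS98}.

Suppose first that $S$ is none of the following groups:
\begin{enumerate}[\rm(i)]
\item $\operatorname{PSL}_n^\eps(q)$ with $n\ge3$;
\item $\ty D_4(q)$;
\item $\ty E_6(q)$ or ${}^2\ty E_6(q)$ with three diagonal automorphisms modulo inner ones.
\end{enumerate}
Then $\Out(S)$ is the direct product of a $2$-group and a cyclic group of odd order. If the Schur multiplier is not a $2$-group, then $\Out(S)$ is a $2$-group. So Corollary~\ref{cor:small} applies.

Now let $S$ be as in (i), (ii) or (iii). Suppose that $\nu$ is non-trivial on the exceptional part of the multiplier. Then $\Out(S)_\nu$ is a $2$-group. Indeed, either $\Out(S)$ is a $2$-group, or $S$ is one of $\operatorname{PSL}_3(4)$, $\operatorname{PSU}_6(2)$, $\ty D_4(2)$, ${}^2\ty E_6(2)$. In these four cases the outer automorphisms of order $3$ act without non-trivial fixed points on the exceptional part. Corollary~\ref{cor:small} applies again. We may thus assume that $\nu$ is a central character of the simply connected group.

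Case (i) follows from Lemma~\ref{lem:crit} and Propositions~\ref{prop:Anon} and~\ref{prop:Adef}. In cases (ii) and (iii), suppose that $\nu\ne1$, and let $\ell$ be its order. Then $\ell\ne p$ and $\Out(S)_\nu$ is $\ell$-hypoelementary, so Proposition~\ref{prop:hypo} applies. That proposition also covers ${}^2\ty E_6(q)$ for $p\ne3$, since its outer automorphism group is $3$-hypoelementary. All remaining pairs are covered by Theorem~\ref{thm:DE}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:transfer}]
Let $\iota$ be as in Theorem~\ref{thm:main} and let $\vhi\in\IBr(G)$. Choose $c\in C$ such that $\chi_0=\iota(\vhi)^c$ has the stated properties, and put $\vhi_0=\vhi^c$. Then $\iota(\vhi_0)=\chi_0$, so the two characters have the same stabilizers in $A$, $C$ and $D$. The class $c_A(\vhi_0)=c_A(\chi_0)$ restricts trivially to $D_{\vhi_0}/G$. Hence $\vhi_0$ extends to $D_{\vhi_0}$.
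\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orbits}]
Apply Theorem~\ref{thm:main} with $A=G\rtimes B$.
\end{proof}

\end{document}
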